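\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\IP{\mathbb P}
\newcommand\IQ{\mathbb Q}
\newcommand\IZ{\mathbb Z}
\newcommand\IC{\mathbb C}
\newcommand\IF{\mathbb F}
\newcommand\kbar{\overline{k}}
\newcommand\Gt{\widetilde{G}}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\cR{\mathcal R}
\newcommand\ur{\mathrm{ur}}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\dev{dev}

\begin{document}

\title[Counting points on quotients by finite groups]{Counting points of bounded height on quotients of projective space by finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11G50; Secondary 11G35, 11R45}
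\keywords{Height, Manin's conjecture, quotient variety, counting number fields}

\begin{abstract}
We count rational points of bounded height on the quotient of projective $n$-space by a finite group $G$, over an arbitrary number field. For large $n$ we obtain the asymptotic formula predicted by Manin's conjecture, with a power saving, for every primitive $G$ without a large alternating composition factor. The main new tool is a bound for the number of $G$-extensions with bounded product of ramified primes, in which the exponent is roughly $\sqrt n$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ of degree $m$ with algebraic closure $\kbar$, and let $H$ be the absolute multiplicative Weil height. By Schanuel's Theorem \cite{Scha} there are asymptotically $S_k(n)X^{m(n+1)}$ points of height at most $X$ in $\IP^n(k)$, where $S_k(n)$ is an explicit constant. For the points of degree $e$ over $k$ one may try to add up these formulae over all extensions $K/k$ of degree $e$. This leads to
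\begin{equation}\label{sumfields}
\Big(\sum_K S_K(n)\Big)X^{me(n+1)}.
\end{equation}
Schmidt \cite{SchII} and Gao \cite{Gao} showed that (\ref{sumfields}) is correct for $k=\IQ$ and $n>e$. Widmer \cite{W} established it for all $k$ when $n>5e/2+4+2/(me)$, and Guignard \cite{Gu} later extended these results. For $n=1<e$ the answer is different, and is due to Masser and Vaaler \cite{MV}.

A point of degree $e$, taken together with its conjugates, is a rational point of $(\IP^n)^e/S_e$. So these theorems count rational points on a quotient by a finite group, and it is natural to ask what happens for other groups. Let $G$ be a finite subgroup of $\mathrm{PGL}_{n+1}(k)$ without reflections. Then $\IP^n/G$ is a singular Fano variety of Picard rank one. If its singularities are terminal, then Manin's conjecture \cite{FMT}, in the form given to it by Batyrev and Tschinkel \cite{BT}, predicts that the number of rational points outside an exceptional set grows linearly with the anticanonical height. Yasuda \cite{Ya} studied the conjecture for such quotients, and related it by a heuristic argument to Malle's conjecture on the number of $G$-extensions of $k$. Diagonal groups give toric varieties, for which see \cite{BT}. For a general $G$ it is not even known whether $k$ has an extension with group $G$. We know of no earlier case of the conjecture in which $G$ is a non-abelian simple group acting irreducibly with terminal quotient.

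In this article we prove the predicted formula for all primitive groups in large dimension, apart from those that involve a large alternating group. Write $\Gt$ for the preimage of $G$ in $\mathrm{SL}_{n+1}(\kbar)$. For a point $P$ with coordinate vector $x$ put
\[
H_G(P)=H\big((gx)_{g\in \Gt}\big).
\]
This height is $G$-invariant and comparable to $H$, and $H_G^{m(n+1)}$ is an anticanonical height on the quotient. For a set $\mathcal S$ of points let
\[
Z(\mathcal S,X)=|\{P\in \mathcal S;\ H_G(P)\leq X\}|.
\]
Suppose $U\subseteq \IP^n$ is a $G$-stable open set, defined over $k$, on which $G$ acts freely. Let $U(k;G)$ be the set of $P$ in $U(\kbar)$ all of whose conjugates over $k$ lie in the orbit $GP$. It maps $|G|$-to-one onto $(U/G)(k)$.

The group $G$ is called \emph{quasi-primitive} if $\Gt$ acts irreducibly on $\kbar^{n+1}$, and every normal subgroup of $\Gt$ acts by a multiple of one irreducible representation. Primitive groups have this property by Clifford's Theorem. So do all irreducible groups $G$ that are non-abelian and simple.

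\begin{theorem}\label{thintro}
There is an absolute constant $n_0$ with the following property. Let $k$ be a number field of degree $m$, let $n\geq n_0$, and let $G\subseteq \mathrm{PGL}_{n+1}(k)$ be a finite quasi-primitive group without composition factors $A_r$ with $r>n^{1/40}$. Then there are a dense open set $U$ as above and positive constants $D$ and $\eta$ such that
\[
Z(U(k;G),X)=DX^{m(n+1)}+O(X^{m(n+1)-\eta})
\]
for $X\geq 1$. The numbers $D$ and $\eta$ and the implied constant depend only on $k$, $n$ and $G$.
\end{theorem}

Thus the formula holds for every non-trivial irreducible projective representation of all but finitely many simple groups of Lie type. The set $U$ is explicit. As in (\ref{sumfields}) the constant $D$ is a convergent sum of Schanuel constants, now indexed by homomorphisms from $\mathrm{Gal}(\kbar/k)$ to $G$. We deduce Theorem \ref{thintro} from a more general result that does not require irreducibility.

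Here is an example of the latter. Take $k=\IQ$ and a large prime $p$, and let $G=\mathrm{PGL}_2(\IF_p)$ permute the $p+1$ coordinates of $\IP^p$ as it permutes $\IP^1(\IF_p)$. Then
\[
Z(U(\IQ;G),X)=DX^{p+1}+O(X^{p+1-\eta}),
\]
and every continuous homomorphism $\mathrm{Gal}(\overline{\IQ}/\IQ)\to \mathrm{PGL}_2(\IF_p)$, odd or even, contributes a positive term to $D$.

Like Schmidt, Gao and Widmer we count over one field at a time and then sum. The difficulty lies in the number of fields. Let $Q$ be the norm of the product of the ramified primes of a field. Its contribution carries a factor of about $Q^{-a}$, where $a\leq (n+1)/2$ measures the singularities. The known general bounds for the number of fields \cite{SchF,EV,Co,LOT,LO} rest on determining a field by the values of invariants. In $n+1$ variables one needs at least $n+1$ invariants, and each value costs a power of $Q$. The exponent obtained in this way is therefore at best linear in $n$, which is not enough. We prove a bound with exponent about $\sqrt n$. In the example above it shows that the number of homomorphisms with $Q\leq T$ is $\ll T^{O(p^{1/2}(\log p)^{3/2})}$, whereas \cite{LOT} gives the exponent $O(p(\log p)^2)$.

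For this we place the small integral vectors of all the fields into a single determinant of invariants, in the manner of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}. Only a proportion $1/|G|$ of all forms is invariant. But the orders of vanishing of monomials in many variables concentrate around their mean, as in Roth's work \cite{Ro}, and so little is lost. To make the determinant non-zero we select the vectors by random linear congruences, a device familiar from Valiant and Vazirani \cite{VV}.

The article is organized as follows. In Section \ref{twists} we attach a lattice to each homomorphism into $G$. Section \ref{main} contains the general statements. In Section \ref{proof} we derive the asymptotic formulae from the bound for the number of fields, and in Section \ref{fields} we prove that bound.

\section{Heights on twisted spaces}\label{twists}

The decomposition into twists described here is standard; compare the untwisting in \cite{Ya}. We need it with estimates that are uniform in the twist.

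\subsection{Preliminaries}

Throughout $G\neq 1$ is a finite subgroup of $\mathrm{PGL}_{n+1}(k)$, and
\[
N=n+1,\qquad f=|\Gt|=N|G|,\qquad L=\log(3|G|).
\]
The scalars in $\Gt$ form the group $\mu_N$ of $N$-th roots of unity, and $\Gt$ is stable under $\Gamma=\mathrm{Gal}(\kbar/k)$.

For each place $v$ of $k$ we fix an embedding $\kbar\subseteq \kbar_v$, with decomposition group $\Gamma_v$. We write $d_v$ for the local degree, and $|\cdot|_v$ for the absolute value on $\kbar_v$ that extends the usual one on $\IQ$. For finite $v$ let $\cO_v$, $\pi_v$, $q_v$ and $I_v$ be the valuation ring of $k_v$, a uniformizer, the size of the residue field and the inertia group. Let $k_v^{\ur}$ be the maximal unramified extension, with valuation ring $\cO_v^{\ur}$. We normalize $\ord_v$ on $\kbar_v$ by $\ord_v\pi_v=1$, so that $|\alpha|_v^{d_v}=q_v^{-\ord_v\alpha}$. For a vector $x$ we let $|x|_v$ be the maximum and $\ord_vx$ the minimum over the coordinates. Finally put
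\[
\|x\|_v=\max_{g\in \Gt}|gx|_v,\qquad \|x\|=\max_{v\mid\infty}\|x\|_v .
\]

Fix a finite set $S$ of places containing the infinite ones and those dividing $f$. We take it so large that the ring of $S$-integers is principal, and that $\Gt\subseteq \mathrm{SL}_N(\cO_v^{\ur})$ for $v\notin S$. Then $\|x\|_v=|x|_v$ for $v\notin S$.

Two invariants of the action will be needed. Fix an embedding $\kbar\subseteq\IC$, and write the eigenvalues of $g\in\Gt$ as $\exp(2\pi i a_j)$ for $1\leq j\leq N$. With $\{\cdot\}$ for the fractional part, the \emph{minimal age} of $G$ is
\[
a=\min\sum_{j=1}^N\{a_j-t\},
\]
where the minimum is over all non-scalar $g$ and all real $t$. It is attained with $t$ equal to some $a_j$. By the Reid--Tai criterion $a>1$ means that $G$ has no reflections and $\IP^n/G$ is terminal.

Next let $b$ be a positive integer. Let $U_b$ be the set of points $P$ such that the $|G|$ points $gP$ are distinct and impose independent conditions on the forms of degree $b$. This set is open, $G$-stable and defined over $k$, and it is non-empty for large $b$. We fix a $b$ with $U=U_b\neq\emptyset$. The complement of $U$ then lies in a hypersurface of degree $b|G|$, given by a minor.

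Unless stated otherwise, the constants in $\ll$, $\gg$, $\asymp$ and $O$ depend only on $k$, $n$, $G$ and $b$.

\subsection{Twisted spaces}

A point $P$ in $U(k;G)$ determines a continuous homomorphism $\phi:\Gamma\to G$ through
\begin{equation}\label{defphi}
\phi(\tau)\,\tau P=P\qquad(\tau\in\Gamma),
\end{equation}
and $k(P)$ is the fixed field of its kernel. Let $\cT$ be the set of all $\phi$ that arise in this way. It contains the trivial homomorphism. If $G$ lifts isomorphically to $\mathrm{GL}_N(k)$, then by Hilbert's Theorem 90 it contains every continuous homomorphism. We put
\[
S_\phi=\{v\notin S;\ \phi(I_v)\neq 1\},\qquad Q_\phi=\prod_{v\in S_\phi}q_v .
\]
We shall often use that $c^{|S_\phi|}\ll_c Q_\phi$ for any constant $c\geq1$.

\begin{lemma}\label{lift}
Each $\phi$ in $\cT$ lifts to a continuous cocycle $\rho:\Gamma\to\Gt$ that is trivial on $I_v$ for all $v\notin S\cup S_\phi$.
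\end{lemma}

\begin{proof}
Let $x$ represent a point $P$ of $U$ satisfying (\ref{defphi}). For large $j$ there is a form of degree $jN$ that vanishes at all points of $GP$ except $P$. Its average over $\Gt$ is an invariant form that does not vanish at $x$. The invariant forms of given degree have a basis over $k$. So there are invariant forms $F$ and $F'$ over $k$, of degrees $jN$ and $(j+1)N$, that do not vanish at $x$. Scale $x$ so that $F(x)=F'(x)$. For $\tau$ in $\Gamma$ we have $\tau x=\lambda gx$ for some $g\in\Gt$ and some scalar $\lambda$. Evaluating $F'/F$ gives $\lambda^N=1$. Hence
\begin{equation}\label{orbit}
\tau x\in \Gt x\qquad(\tau\in\Gamma).
\end{equation}

Let $v\notin S\cup S_\phi$, and let $u$ be a coordinate of $x$ with $|u|_v=|x|_v$. Since $I_v$ fixes $P$, it fixes $x/u$, and it multiplies $x$ by elements of $\mu_N$. Thus $u^N\in k_v^{\ur}$. As the $S$-integers form a principal ring, there is a $\lambda\in k^*$ with $|\lambda|_v=|x|_v^{-N}$ for all these $v$. Replace $x$ by $\lambda^{1/N}x$. This preserves (\ref{orbit}). Now $u$ is an $N$-th root of a unit of $k_v^{\ur}$, and $v\nmid N$, so $I_v$ fixes $x$. Define $\rho(\tau)$ as the unique element of $\Gt$ with $\rho(\tau)\tau x=x$.
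\end{proof}

We fix one such $\rho$ for each $\phi$ in $\cT$ and set
\[
V_\phi=\{x\in\kbar^N;\ \rho(\tau)\tau x=x\text{ for all }\tau\in\Gamma\}.
\]
By Hilbert's Theorem 90 a $k$-basis of $V_\phi$ is a $\kbar$-basis of $\kbar^N$, and the points satisfying (\ref{defphi}) are exactly those of $\IP(V_\phi)$. With $U_\phi=U\cap \IP(V_\phi)$ we get the disjoint union
\begin{equation}\label{union}
U(k;G)=\bigcup_{\phi\in\cT}U_\phi .
\end{equation}
For $x\neq0$ in $V_\phi$ the group $\Gamma$ permutes the vectors $gx$, and so
\[
H_G(x)=\prod_v\|x\|_v^{d_v/m}.
\]
Since $\Gt\subseteq\mathrm{SL}_N$, the determinant of any $N$ vectors of $V_\phi$ lies in $k$. So does the value on $V_\phi$ of any invariant form over $k$.

Let $V_{\phi,v}$ be the $k_v$-span of $V_\phi$ in $\kbar_v^N$. It consists of the vectors with $\rho(\tau)\tau x=x$ for all $\tau\in\Gamma_v$, and so depends only on the restriction of $\rho$ to $\Gamma_v$. For each $v$ there are only finitely many such restrictions, as $k_v$ has finitely many extensions of each degree. For $v\notin S$ there are at most $f^2$, because the tame quotient of $\Gamma_v$ has two topological generators. For finite $v$ put
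\[
\Lambda_{\phi,v}=\{x\in V_{\phi,v};\ \|x\|_v\leq1\},
\]
and let $\Lambda_\phi$ be the set of $x$ in $V_\phi$ that lie in every $\Lambda_{\phi,v}$. Heights are at least $1$, so $\|x\|\geq1$ for all $x\neq 0$ in $\Lambda_\phi$.

\subsection{The lattices}

\begin{lemma}\label{local}
Let $v\notin S$. There are a basis $u_1,\dots,u_N$ of $(\cO_v^{\ur})^N$ and numbers $a_{v,i}$ in $[0,1)\cap f^{-1}\IZ$, depending only on the restriction of $\rho$ to $\Gamma_v$, with
\[
V_{\phi,v}\otimes k_v^{\ur}=\bigoplus_i k_v^{\ur}\pi_v^{a_{v,i}}u_i,\qquad
\Lambda_{\phi,v}\otimes \cO_v^{\ur}=\bigoplus_i \cO_v^{\ur}\pi_v^{a_{v,i}}u_i .
\]
If $v\notin S_\phi$ then all $a_{v,i}$ vanish. If $v\in S_\phi$ then $\sum_i\{a_{v,i}-t\}\geq a$ for all real $t$.
\end{lemma}

\begin{proof}
On $I_v$ the cocycle $\rho$ is a homomorphism. As $v\nmid f$ it factors through the tame character $\chi(\tau)=\tau(\pi_v^{1/f})/\pi_v^{1/f}$, and it can be diagonalized over $\cO_v^{\ur}$. Write $\rho(\tau)u_i=\chi(\tau)^{-fa_{v,i}}u_i$. The space $V_{\phi,v}\otimes k_v^{\ur}$ consists of the vectors fixed by the twisted action of $I_v$, which gives the first formula. Its unit ball is $\Lambda_{\phi,v}\otimes\cO_v^{\ur}$ by unramified descent, which gives the second. Choose $\tau$ with $\chi(\tau)=\exp(-2\pi i/f)$. Then $\rho(\tau)$ generates $\rho(I_v)$ and has the eigenvalues $\exp(2\pi i a_{v,j})$. It is trivial for $v\notin S_\phi$ and non-scalar for $v\in S_\phi$.
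\end{proof}

For a family $t=(t_v)_{v\in S_\phi}$ of numbers in $[0,1)\cap f^{-1}\IZ$ we define
\begin{gather*}
\Lambda_\phi(t)=\{x\in\Lambda_\phi;\ \ord_vx\geq t_v\text{ for }v\in S_\phi\},\\
\nu(t)=\prod_{v\in S_\phi}q_v^{t_v},\qquad w_v(t)=\sum_i\{a_{v,i}-t_v\}.
\end{gather*}
We also put
\[
\Delta_\phi=\prod_{v\in S_\phi}q_v^{w_v(0)}\leq Q_\phi^N .
\]

\begin{lemma}\label{wedge}
If $x_1,\dots,x_j$ in $\Lambda_\phi(t)$ are linearly independent over $k$, then
\[
\prod_{i=1}^j\|x_i\|^m\gg \nu(t)^j\prod_{v\in S_\phi}q_v^{\max\{0,\,w_v(t)-(N-j)\}} .
\]
\end{lemma}

\begin{proof}
The vector $y=x_1\wedge\dots\wedge x_j$ is non-zero, and its conjugates over $k$ have the form $gy$ with $g\in\Gt$. We have $|gy|_v\ll\prod_i\|x_i\|$ at the infinite places and $|gy|_v\leq1$ at the finite ones. Let $v\in S_\phi$. By Lemma \ref{local} the coefficient of $u_i$ in a vector of $\Lambda_\phi(t)$ has order at least $t_v+\{a_{v,i}-t_v\}$. Hence
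\[
\ord_v(gy)=\ord_v y\geq jt_v+\max\{0,\,w_v(t)-(N-j)\}.
\]
The claim follows from $H(y)\geq1$.
\end{proof}

\begin{lemma}\label{basis}
There is a $k$-basis $x_1,\dots,x_N$ of $V_\phi$ in $\Lambda_\phi$ with
\[
\prod_i\|x_i\|^m\ll\Delta_\phi\qquad\text{and}\qquad \|x_i\|^m\ll Q_\phi\quad(1\leq i\leq N).
\]
It is an $\cO_v$-basis of $\Lambda_{\phi,v}$ whenever $v\notin S$ and $q_v>c_0$, where $c_0$ does not depend on $\phi$.
\end{lemma}

\begin{proof}
Identify $V_\phi$ with $k^N$ through a basis of determinant $1$. For $v\notin S$ the unit ball of $\|\cdot\|_v$ then has volume $q_v^{-\sum_ia_{v,i}}$ relative to $\cO_v^N$, by Lemma \ref{local}. For $v\in S$ its volume depends only on the restriction of $\rho$ to $\Gamma_v$, and so is $\asymp1$. Minkowski's second theorem in its adelic form (\cite{BV} Theorem 3) gives independent vectors satisfying the first inequality. Lemma \ref{wedge} with $t=0$ shows that the product over any $N-1$ of them is $\gg\Delta_\phi/Q_\phi$. This gives the second inequality.

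The determinant of the $x_i$ is a non-zero integer of $k$ of norm $\ll\Delta_\phi$. At $v\notin S$ its order is at least $\sum_ia_{v,i}$, and it is larger by at least $1$ unless the $x_i$ are a basis of $\Lambda_{\phi,v}$. The last assertion follows.
\end{proof}

\section{The main result}\label{main}

For a norm $\psi$ on $k_v^N$ we define
\[
\omega_v(\psi)=\frac1{\vol B_v}\int_{B_v}\Big(\frac{|z|_v}{\psi(z)}\Big)^{d_vN}dz,\qquad B_v=\{z\in k_v^N;\ |z|_v\leq1\}.
\]
If $\psi$ takes its values in $|k_v|_v$, then polar coordinates show that $\omega_v(\psi)$ is the volume of the unit ball of $\psi$ divided by $\vol B_v$. For $\phi$ in $\cT$ we take the basis from Lemma \ref{basis} and put
\begin{equation}\label{defD}
\psi_v(z)=\|z_1x_1+\dots+z_Nx_N\|_v,\qquad D_\phi=S_k(n)\prod_v\omega_v(\psi_v).
\end{equation}
Almost all factors are $1$, and $D_\phi>0$.

\begin{theorem}\label{thmain}
Let $G$ have minimal age $a$, let $U=U_b$ be non-empty, and suppose that
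\begin{equation}\label{cond}
a\geq 110\,b^2\sqrt{NL}.
\end{equation}
Then $\sum_{\phi\in\cT}D_\phi$ converges. There is an $\eta>0$ such that for every subset $\cT'$ of $\cT$ and all $X\geq1$
\[
\sum_{\phi\in\cT'}Z(U_\phi,X)=\Big(\sum_{\phi\in\cT'}D_\phi\Big)X^{mN}+O(X^{mN-\eta}).
\]
For $\cT'=\cT$ the left-hand side is $Z(U(k;G),X)$.
\end{theorem}

The proof depends on the following bound, for which (\ref{cond}) is not needed.

\begin{theorem}\label{thfields}
Suppose $U_b$ is non-empty, and put $\theta=26\,b\sqrt{NL}$. Then for $T\geq1$
\[
|\{\phi\in\cT;\ Q_\phi\leq T\}|\ll T^{\theta}.
\]
\end{theorem}

Condition (\ref{cond}) can be verified from the character of the representation.

\begin{corollary}\label{cortrace}
Let $0<\delta\leq1$, and suppose that $|\tr g|\leq(1-\delta)N$ for all non-scalar $g$ in $\Gt$. If
\[
n\geq10^8\,\delta^{-6}L^5,
\]
then Theorems \ref{thmain} and \ref{thfields} apply with $b=\lceil 2L/\delta\rceil$.
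\end{corollary}

A non-trivial element of $\mathrm{PGL}_2(\IF_p)$ fixes at most two points of $\IP^1(\IF_p)$. So the example in the introduction follows with $\delta=1/2$. The classification of finite simple groups is used only to pass from Corollary \ref{cortrace} to Theorem \ref{thintro}.

Taking for $\cT'$ the surjective homomorphisms we count the points that come from no intermediate cover of $\IP^n\to\IP^n/G$. These are the points that Yasuda \cite{Ya} proposes to count. They have positive density as soon as one of them lies in $U$.

Some lower bound on $a$ is necessary, since for $a<1$ a larger order of growth is expected (see \cite{Ya} Conjecture 1.1). The conjecture itself asks only for $a>1$, and our method does not reach that far. In particular it says nothing about the action of $A_{n+2}$ on $\IP^n$, where $a=1$. Nor does it give a new range for (\ref{sumfields}).

\section{Proof of the main result}\label{proof}

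In this section we assume Theorem \ref{thfields}.

\subsection{Three lemmas on a single twist}

Fix $\phi$ in $\cT$ and write $Q=Q_\phi$. The first lemma adapts the argument behind Silverman's discriminant inequality \cite{Si}.

\begin{lemma}\label{silverman}
If $P\in U_\phi$ then $Q\ll H_G(P)^{4mb}$.
\end{lemma}

\begin{proof}
The field $K=k(P)$ is Galois over $k$, say of degree $e\leq|G|$. Choose coordinates of $P$ in $K$ and let $\mathfrak A$ be the fractional ideal they generate. The $e$ conjugates of $P$ lie in $GP$, so they impose independent conditions on the forms of degree $b$. Hence there is a basis of $K/k$ consisting of monomials of degree $b$ in the coordinates. Its discriminant lies in $N_{K/k}(\mathfrak A)^{2b}D_{K/k}$, where $D_{K/k}$ is the relative discriminant. Taking norms and using Hadamard's inequality we get
\[
N_{k/\IQ}(D_{K/k})\leq e^{me}H(P)^{2bme}.
\]
Each $v$ in $S_\phi$ ramifies in the Galois extension $K/k$, so $\ord_vD_{K/k}\geq e/2$. The left-hand side is therefore at least $Q^{e/2}$, and $H\leq H_G$.
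\end{proof}

\begin{lemma}\label{upper}
For $X\geq1$ we have $Z(U_\phi,X)\ll Q^{1-a/(4b)}X^{mN}$.
\end{lemma}

\begin{proof}
Let $y\in V_\phi$ represent a point of height at most $X$, and put $t_v=\{\ord_vy\}$ for $v\in S_\phi$. The $\lambda$ in $k$ with $\lambda y\in\Lambda_\phi(t)$ form a fractional ideal of norm $\asymp\nu(t)\prod_{v\nmid\infty}\|y\|_v^{d_v}$. By Minkowski's first theorem the point has a representative $x$ in $\Lambda_\phi(t)$ with $\|x\|\leq R$, where $R^m\asymp\nu(t)X^m$.

There are $f^{|S_\phi|}\ll Q$ choices of $t$. Fix one, and let $j$ be the dimension of the $k$-span of the vectors in $\Lambda_\phi(t)$ with $\|x\|\leq R$. Among these vectors choose successively $y_1,\dots,y_j$, each as short as possible subject to $k$-independence. As a $\mathbb Z$-lattice $\Lambda_\phi(t)$ has at most $m(i-1)$ successive minima below $\|y_i\|$, and at most $mj$ that do not exceed $R$. So the number of vectors is
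\[
\ll\prod_{i=1}^j\Big(\frac R{\|y_i\|}\Big)^m\ll X^{mj}Q^{-\max\{0,\,a-(N-j)\}}\leq X^{mN}\min\{X^m,Q\}^{-a}.
\]
Here we used Lemma \ref{wedge} and $w_v(t)\geq a$. If $Z(U_\phi,X)\neq0$, then Lemma \ref{silverman} gives $\min\{X^m,Q\}\gg Q^{1/(4b)}$.
\end{proof}

For small $Q$ we need an asymptotic formula. We use the following case of Widmer's theorem on adelic-Lipschitz heights (\cite{W} Theorem 3.1 with $e=1$, together with Remark 1 there).

\begin{theorem}[Widmer]\label{widmer}
Let $n\geq2$. For each place $v$ let $\psi_v$ be a norm on $k_v^N$, equal to $|\cdot|_v$ for almost all $v$. For finite $v$ suppose that it is ultrametric with values in $|k_v|_v$. Suppose $\psi_v\geq c_v|\cdot|_v$, where $c_v\leq1$ lies in $|k_v^*|_v$ and almost all $c_v$ are $1$. Put $C=\max_{v\mid\infty}c_v^{-1}\prod_{v\nmid\infty}c_v^{-d_v/m}$. Then for all $X>0$ the number of $z$ in $\IP^n(k)$ with $\prod_v\psi_v(z)^{d_v/m}\leq X$ is
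\[
S_k(n)\prod_v\omega_v(\psi_v)\,X^{mN}+O(C^{2mN}X^{mN-1}),
\]
with an implied constant depending only on $k$ and $n$.
\end{theorem}

Our norms need not have their values in $|k_v|_v$. The same difficulty arises in the work of Frei and Widmer \cite{FW}. Here it can be removed by a simple identity.

\begin{lemma}\label{asymp}
Let $n\geq2$. There is a constant $c$, independent of $\phi$, such that for $X\geq1$
\[
Z(U_\phi,X)=D_\phi X^{mN}+O(Q^cX^{mN-1}).
\]
\end{lemma}

\begin{proof}
Let $\psi_v$ be as in (\ref{defD}). The determinant $\Theta$ of $x_1,\dots,x_N$ is a non-zero integer of $k$, and its conjugates and their inverses are $\ll Q^{O(1)}$. By Cramer's rule $\psi_v\geq|\Theta|_v|\cdot|_v$ at the finite places, and $\psi_v\gg Q^{-O(1)}|\cdot|_v$ at the infinite ones. So we can take $C\ll Q^{O(1)}$.

Outside $S\cup S_\phi$ the values of $\psi_v$ lie in $|k_v|_v$. Let $v$ be a finite place in $S\cup S_\phi$. For $x$ in $V_{\phi,v}$ the coordinates of the vectors $gx$ have degree at most $f$ over $k_v$. So the non-zero values of $\psi_v$ are powers of $\xi=|\pi_v|_v^{1/r}$, where $r=f!$. For $0\leq i<r$ let $\psi_{v,i}\geq\psi_v$ be the norm with values in $|k_v|_v$ whose unit ball is $\{\psi_v\leq\xi^i\}$. For $s>0$ and $u=q_v^{-s/(mr)}$ we claim that
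\begin{equation}\label{identity}
\psi_v(z)^{-sd_v/m}=\frac{1-u}{1-u^r}\sum_{i=0}^{r-1}u^{-i}\,\psi_{v,i}(z)^{-sd_v/m}.
\end{equation}
By homogeneity we may assume $\psi_v(z)=\xi^j$ with $0\leq j<r$. Then $\psi_{v,i}(z)$ is $1$ for $i\leq j$ and $\xi^{-r}$ for $i>j$. The sum is therefore $u^{-j}(1+u+\dots+u^{r-1})$, which proves (\ref{identity}).

Expand $(1-u^r)^{-1}$ as a geometric series and multiply over the places. For every $P$ in $\IP(V_\phi)$ this gives
\[
H_G(P)^{-s}=\sum_\iota\epsilon_\iota\big(\lambda_\iota H_\iota(P)\big)^{-s}\qquad(s>0).
\]
Here $\epsilon_\iota=\pm1$, the positive numbers $\lambda_\iota$ tend to infinity, and each $H_\iota$ is one of finitely many heights to which Theorem \ref{widmer} applies with the above $C$. None of these data depend on $P$. For $mN-1\leq s\leq mN$ we have
\[
\sum_\iota\lambda_\iota^{-s}\leq\prod_{v}4rq_v^{N}\ll Q^{N+1},
\]
the product being over the finite places in $S\cup S_\phi$. By the uniqueness of the coefficients of a general Dirichlet series,
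\[
Z(\IP(V_\phi),X)=\sum_\iota\epsilon_\iota\,|\{P\in\IP(V_\phi);\ H_\iota(P)\leq X/\lambda_\iota\}| .
\]
Apply Theorem \ref{widmer} to each term. The errors add up to $O(Q^{O(1)}X^{mN-1})$. The main terms add up to $D_\phi X^{mN}$, by (\ref{identity}) with $s=mN$.

It remains to remove the points outside $U$. A point of height at most $X$ has coordinates $z_i$ that are integers of $k$ with conjugates $\ll CX$. If it is not in $U$, then $z$ lies on a fixed hypersurface of degree $b|G|$. There are $\ll(CX)^{mn}$ such $z$, and $mn\leq mN-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmain}}

Since $a\leq N$, condition (\ref{cond}) forces $n\geq2$. As $\sqrt{NL}>1.89$ it also gives $a/(4b)\geq\theta+2$. By Theorem \ref{thfields} and dyadic summation
\[
\sum_{Q_\phi>T}Q_\phi^{1-a/(4b)}\ll T^{-1}\qquad(T\geq1).
\]
Lemmas \ref{upper} and \ref{asymp} show that $D_\phi\ll Q_\phi^{1-a/(4b)}$. Hence $\sum_\phi D_\phi$ converges, and the $\phi$ with $Q_\phi>T$ contribute $O(T^{-1}X^{mN})$ to both the count and the main term. For the other $\phi$ we use Lemma \ref{asymp}, with a total error $O(T^{\theta+c}X^{mN-1})$. Now choose $T=X^\eta$ with $\eta=1/(\theta+c+1)$. The last assertion of the theorem is (\ref{union}). \qed

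\subsection{Proof of Corollary \ref{cortrace}}

We begin with a standard large deviation estimate. It will be used again in Section \ref{fields}.

\begin{lemma}\label{deviation}
Let $w_1,\dots,w_N$ be in $[0,1]$ with sum $W$. Let $(p_1,\dots,p_N)$ be uniformly distributed on the simplex $p_i\geq0$, $\sum p_i=1$. Then for $t>0$ the probability that $W-N\sum w_ip_i\geq t$ is at most $\exp(-t^2/(4N))$.
\end{lemma}

\begin{proof}
We may assume $t\leq W$. Write $p_i=E_i/\sum_jE_j$ with independent exponential variables $E_i$ of mean $1$. The event becomes $\sum c_iE_i\geq0$, where $c_i=(W-t)/N-w_i$. We have $|c_i|\leq1$ and $\sum c_i=-t$. With $\lambda=t/(2N)\leq1/2$ Markov's inequality bounds the probability by
\[
\prod_i(1-\lambda c_i)^{-1}\leq\exp(-\lambda t+\lambda^2N)=\exp(-t^2/(4N)).\qedhere
\]
\end{proof}

Now assume the hypotheses of the corollary. Let $g$ be non-scalar with eigenvalues $\zeta_j=\exp(2\pi ia_j)$. For real $t$ we have
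\[
(1-\delta)N\geq\sum_j\cos(2\pi\{a_j-t\})\geq N-2\pi\sum_j\{a_j-t\}.
\]
Hence $a\geq\delta N/(2\pi)$.

Choose a $\Gt$-invariant Hermitian product on $\IC^N$ and a random unit vector $x$. In an orthonormal eigenbasis of $g$ we have $\langle gx,x\rangle=\sum\zeta_jp_j$, with $(p_j)$ uniform on the simplex. Apply Lemma \ref{deviation} with $t=\delta N/6$ to the four families $w_j=(1\pm\Re\zeta_j)/2$ and $w_j=(1\pm\Im\zeta_j)/2$. Outside an event of probability at most $4\exp(-\delta^2N/144)$ we get
\[
|\langle gx,x\rangle|\leq 1-\delta+\sqrt2\,\delta/3\leq1-\delta/2 .
\]
The left-hand side depends only on the image of $g$ in $G$, and $4|G|\exp(-\delta^2N/144)<1$. So some $x$ satisfies this for all non-scalar $g$.

Let $g_i$ run over representatives of $G$ in $\Gt$. The Gram matrix of the vectors $(g_ix)^{\otimes b}$ has diagonal entries $1$. Its other entries have modulus at most $\exp(-b\delta/2)\leq1/(3|G|)$. It is therefore invertible, and $U_b$ is non-empty. Finally $b\leq3L/\delta$, so that
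\[
110\,b^2\sqrt{NL}\leq990\,\delta^{-2}L^{5/2}\sqrt N\leq\delta N/10\leq a .
\]
This is (\ref{cond}). \qed

\subsection{Proof of Theorem \ref{thintro}}

In this subsection the implied constants are absolute, and $G$ is quasi-primitive. We need two facts about a finite non-abelian simple group $A$. By Liebeck and Shalev (\cite{LiS} Theorem 1.1) every element of $A$ is a product of $O(\log|A|)$ conjugates of any given non-trivial element. By the bounds of Landazuri and Seitz \cite{LaS}, if $A$ is of Lie type and embeds in $\mathrm{PGL}_N(\IC)$, then $\log|A|\ll(\log N)^2$.

Let $F$ be the Fitting subgroup of $\Gt$, and let $E$ be the central product of its components $E_1,\dots,E_s$. These are quasi-simple groups. The group $FE$ contains its centralizer (see \cite{Is} Chapter 9). Every abelian normal subgroup of $\Gt$ is scalar, because $G$ is quasi-primitive. So the centralizer of $FE$ is $\mu_N$, and the centres of $F$, $E$ and the $E_i$ are scalar.

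If $F$ had class $c\geq3$, then the last but one non-trivial term of its lower central series would be abelian, normal and non-central. Hence $F$ has class at most $2$. An element that has a non-trivial scalar commutator with another one has trace zero. So the non-scalar elements of $F$ have trace zero. Representatives of $F/\mu_N$ are then pairwise orthogonal in the space of matrices, and $|F/\mu_N|\leq N^2$.

The group $E$ acts by a multiple of a tensor product of irreducible representations of the $E_i$, each of dimension at least $2$. So $2^s\leq N$. A non-linear irreducible character has a zero by Burnside's Theorem, and so each $E_i$ contains an element of trace zero.

\begin{lemma}\label{tracegap}
For non-scalar $g$ in $\Gt$ we have $1-|\tr g|/N\gg L^{-2}$.
\end{lemma}

\begin{proof}
We measure the distance from the scalars, as Koll\'ar and Larsen \cite{KL} do in their study of ages. Make $\Gt$ unitary. With the Hilbert--Schmidt norm put
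\[
\dev(g)=N^{-1/2}\min_{|\zeta|=1}\|g-\zeta\|_{HS}=(2-2|\tr g|/N)^{1/2}.
\]
This function is subadditive, and invariant under conjugation, inversion and multiplication by $\mu_N$. Hence $\dev([g,h])\leq2\dev(g)$. If $[g,h]$ is a non-trivial scalar then $\dev(g)=\sqrt2$. We have to show $\dev(g)\gg1/L$, and it now suffices to find a non-trivial commutator $[g,h]$ that is scalar or satisfies this bound.

For $g$ in $F$ the bound is clear. For $g$ in $E_i$ an element of trace zero is, up to a scalar, a product of $O(L)$ conjugates of $g$, and the bound follows. A non-scalar $g$ in $E$ has a non-trivial commutator in some $E_i$. Finally, an arbitrary non-scalar $g$ has a non-trivial commutator in $F$ or in $E$.
\end{proof}

Now suppose that $G$ has no composition factor $A_r$ with $r>n^{1/40}$, and let $n$ be large. By the classification the simple quotient $A$ of each $E_i$ satisfies $\log|A|\ll n^{1/40}\log n$. So $J=FE/\mu_N$ has
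\[
\log|J|\ll n^{1/40}(\log n)^2 .
\]
The group $G$ acts faithfully on $FE$ by conjugation. The kernel of its action on $J$ embeds in $\mathrm{Hom}(J,\mu_N)$, which has order at most $|J|$. As $J$ can be generated by $\log_2|J|$ elements we get $|G|\leq|J|^{1+\log_2|J|}$. Thus $L\ll n^{1/20}(\log n)^4$. By Lemma \ref{tracegap} we may take $\delta\gg L^{-2}$, and then
\[
\delta^{-6}L^5\ll L^{17}\ll n^{17/20}(\log n)^{68}.
\]
For $n\geq n_0$ Corollary \ref{cortrace} applies, and gives Theorem \ref{thintro} with $D=\sum_{\phi\in\cT}D_\phi>0$. \qed

\section{Counting number fields}\label{fields}

It remains to prove Theorem \ref{thfields}. We use only Section \ref{twists} and Lemma \ref{deviation}. Put
\[
\kappa=3\sqrt{NL}.
\]
The first lemma says that a determinant of invariants detects the volume of a $v$-adic box, up to an error $\kappa$ in the exponent.

\begin{lemma}\label{determinant}
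There are linearly independent $\Gt$-invariant forms $F_1,\dots,F_M$, with $M\geq1$, of a common degree $d\geq1$ and with integral coefficients in $k$, that have the following property. Let $v\notin S$, let $u_1,\dots,u_N$ be a basis of $(\cO_v^{\ur})^N$, and let $w_1,\dots,w_N$ be in $[0,1]\cap f^{-1}\IZ$ with sum $W$. Suppose $y_1,\dots,y_M$ are vectors in $\kbar_v^N$ in each of which the coefficient of $u_i$ has order at least $w_i$ for all $i$. Then
\[
\ord_v\det\big(F_i(y_j)\big)\geq\frac{Md}N\,(W-\kappa).
\]
\end{lemma}

\begin{proof}
Let $d$ be a large multiple of $N$, and take a basis of all invariant forms of degree $d$. A non-scalar $g$ has trace $O(d^{n-1})$ on the forms of degree $d$. So $M/\binom{d+n}n$ tends to $1/|G|$, and we may assume that it exceeds $\exp(-L)$.

To an exponent vector $\alpha$ of degree $d$ attach $Y(\alpha)=W-(N/d)\sum w_i\alpha_i$. Put $t_0=2\sqrt{NL}$. As $d$ tends to infinity the points $\alpha/d$ become equidistributed on the simplex. By Lemma \ref{deviation} the mean of $\max\{0,Y-t_0\}$ over all $\alpha$ tends to a limit that is at most
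\[
\int_{t_0}^\infty\exp\Big(-\frac{t^2}{4N}\Big)\,dt\leq\frac{2N}{t_0}\exp(-L)=\sqrt{N/L}\,\exp(-L).
\]
So the mean of $Y$ over any $M$ distinct exponent vectors is at most $t_0+\sqrt{N/L}+o(1)$. As $L>1$ this is less than $\kappa$ for large $d$. There are only finitely many families $(w_i)$, and we fix one $d$ that serves for all of them.

Now write the $F_i$ in the coordinates belonging to $u_1,\dots,u_N$. Their coefficients remain integral. By the Cauchy--Binet formula the determinant is an integral linear combination of determinants formed with $M$ distinct monomials. Each of these has order at least $\sum_\alpha\sum_iw_i\alpha_i\geq(Md/N)(W-\kappa)$.
\end{proof}

The second lemma separates small points modulo a large prime. The degree $2b+1$ in its proof is the one found by Blum-Smith and Derksen \cite{BD} for generators of the field of invariants, where $b$ is replaced by their spanning degree.

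\begin{lemma}\label{separation}
Let $x\in\Lambda_\phi$ and $x'\in\Lambda_{\phi'}$ represent points of $U$ in different $G$-orbits, with $\|x\|,\|x'\|\leq R$. Suppose $v\notin S$ and $\ord_v(x'-\lambda x)\geq1$ for some $\lambda\in\cO_v$. Then $q_v\ll R^{m(4b+2)}$.
\end{lemma}

\begin{proof}
Let $g_i$ run over representatives of $G$ in $\Gt$, and let $y$ represent a point outside the orbit of $x$. Then $y^{\otimes(b+1)}$ is not a linear combination of the $(g_ix)^{\otimes(b+1)}$. For otherwise we contract with a linear form that vanishes at $y$ and at no $g_ix$, and obtain a non-trivial relation among the $(g_ix)^{\otimes b}$. So some form of degree $b+1$ vanishes on the orbit of $x$ but not at $y$. The same holds for $x'$. Multiplying by suitable forms of degree $b$ we see that the $2|G|$ vectors $g_ix$, $g_ix'$ impose independent conditions on the forms of degree $2b+1$.

Hence there is a non-zero determinant $\Theta$ whose rows are the values at these vectors of $2|G|$ monomials of degree $2b+1$. The group $\Gamma$ permutes the rows up to factors in $\mu_N$. So $\Theta^{2N}$ is a non-zero integer of $k$. At the infinite places $\Theta$ is $\ll R^{2|G|(2b+1)}$. Subtracting $\lambda^{2b+1}$ times the row of $g_ix$ from the row of $g_ix'$ shows that $\ord_v\Theta\geq|G|$. The product formula completes the proof.
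\end{proof}

\begin{proof}[Proof of Theorem \ref{thfields}]
We use two auxiliary places outside $S$. The first, $v_1$, is fixed, with residue field of size $\ell>\max\{d,c_0\}$. Next let $R^m=c_1T$ with a sufficiently large constant $c_1\geq1$. The second place, $v_2$, has residue field of size
\[
q\asymp T^{4b+2}.
\]
We take it so large that $q>R^m$ and that the conclusion of Lemma \ref{separation} fails for it. This is possible by the prime ideal theorem.

Divide the $\phi$ with $Q_\phi\leq T$ into classes, according to the set $S_\phi$ and to the restrictions of $\rho$ to $\Gamma_v$ for $v$ in $S_\phi\cup\{v_1,v_2\}$. There are $\ll T$ sets $S_\phi$, and $\ll T$ families of restrictions for each. So there are $\ll T^2$ classes. Fix one class $\cR$. Its members share the number $\Delta=\Delta_\phi$, the data of Lemma \ref{local} at each place of $S_\phi$, and the local lattices $\Lambda_1=\Lambda_{\phi,v_1}$ and $\Lambda_2=\Lambda_{\phi,v_2}$. Since $q>T$ we have $v_2\notin S_\phi$.

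\smallskip
\emph{Step 1: many small vectors.} For a class $\gamma$ in $\Lambda_1/\pi_{v_1}\Lambda_1$ let $\Sigma_\gamma$ be the set of $x$ in $\bigcup_{\phi\in\cR}\Lambda_\phi$ that lie in $\gamma$, satisfy $\|x\|\leq R$, and represent a point of $U$.

For $\phi$ in $\cR$ take the basis $x_i$ of Lemma \ref{basis}. It is also a basis of $\Lambda_1$. Consider the vectors $\sum z_ix_i$ in $\gamma$, where $z_i$ is an integer of $k$ whose conjugates have modulus at most $R/(N\|x_i\|)$. These $z$ form a product set, in which the $i$-th factor has $\gg(R/\|x_i\|)^m$ elements. Since $\|x_i\|^m\ll T$, each factor has at least $2b|G|$ elements if $c_1$ is large. Then at most half of the product set lies on a given hypersurface of degree $b|G|$. So $\phi$ contributes $\gg T^N/\Delta$ vectors to $\Sigma_\gamma$. By (\ref{union}) different $\phi$ contribute different vectors. Hence for all $\gamma$
\[
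|\Sigma_\gamma|\geq\sigma,\qquad\text{where }\sigma=c_2|\cR|T^N/\Delta
\]
with a constant $c_2>0$.

\smallskip
\emph{Step 2: a random congruence.} Reduce these vectors into $\Lambda_2/\pi_{v_2}\Lambda_2\cong\IF_q^N$. None of them reduces to zero, as its height would be at most $Rq^{-1/m}<1$. Fix $x$ in $\Sigma_\gamma$, and suppose that the reduction of $x'\in\Sigma_\gamma$ is proportional to that of $x$. By Lemma \ref{separation} the point represented by $x'$ is one of $|G|$ points. That point determines the $\phi'$ with $x'\in\Lambda_{\phi'}$. As non-zero vectors of $\Lambda_{\phi'}$ have norm at least $1$, a $k$-line contains $\ll R^m$ of them with norm at most $R$. So there are at most $c_3T$ such $x'$. In particular $\sigma\leq c_3Tq^N$.

If $\sigma<2\ell^Nc_3T$, then $|\cR|\ll T$, because $\Delta\leq T^N$. Otherwise let $h$ be the largest integer with
\begin{equation}\label{defh}
\sigma q^{-h}\geq2\ell^Nc_3T,
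\end{equation}
so that $0\leq h<N$. Choose $h$ linear forms on $\IF_q^N$ uniformly and independently. Let $Y_\gamma$ be the number of $x$ in $\Sigma_\gamma$ at whose reduction they all vanish. Its mean is $m_\gamma=|\Sigma_\gamma|q^{-h}$. For two vectors with non-proportional reductions the corresponding events are independent. So the variance of $Y_\gamma$ is at most $c_3Tm_\gamma$. By Chebyshev's inequality and (\ref{defh}) the probability that $Y_\gamma=0$ is at most $1/(2\ell^N)$. The probability that the forms are linearly dependent is at most $\sum_{0\leq i<h}q^{i-N}<1/2$.

There are $\ell^N$ classes $\gamma$. So we can choose $h$ independent forms for which all $Y_\gamma$ are positive. Let $\Sigma$ be the set of vectors in $\bigcup_\gamma\Sigma_\gamma$ at whose reductions they vanish.

\smallskip
\emph{Step 3: the determinant.} No non-zero form of degree $d$ vanishes on $\Sigma$. Indeed, write the form in terms of a basis of $\Lambda_1$, and scale it so that its largest coefficient has absolute value $1$ at $v_1$. Its reduction is a non-zero polynomial of degree $d<\ell$. This cannot vanish on all of $\IF_\ell^N$, whereas $\Sigma$ meets every class $\gamma$.

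Consequently there are $y_1,\dots,y_M$ in $\Sigma$ with
\[
\Theta=\det\big(F_i(y_j)\big)\neq0 .
\]
The $y_j$ belong to various lattices $\Lambda_\phi$, but every entry $F_i(y_j)$ is an integer of $k$. The norm of $\Theta$ is $\ll T^{Md}$.

At $v\in S_\phi$ we apply Lemma \ref{determinant} with $w_i=a_{v,i}$. At $v_2$ any basis of $\Lambda_2$ is a basis of $(\cO_{v_2}^{\ur})^N$, by Lemma \ref{local}. We choose one adapted to the $h$ linear forms, and apply Lemma \ref{determinant} with $h$ weights equal to $1$ and the others equal to $0$. Comparing the resulting divisibility with the norm of $\Theta$, and taking the power $N/(Md)$, we obtain
\[
\Delta\,T^{-\kappa}q^{h-\kappa}\ll T^N .
\]
On the other hand $\sigma\ll Tq^{h+1}$ by the maximality of $h$. Hence
\[
|\cR|\ll Tq^{h+1}\Delta T^{-N}\ll(Tq)^{1+\kappa}\ll T^{(4b+3)(1+\kappa)}.
\]
Summing over the $\ll T^2$ classes gives the exponent $2+(4b+3)(1+\kappa)$. Since $b\geq1$ and $\sqrt{NL}>1.89$, this is at most $26\,b\sqrt{NL}$.
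\end{proof}

\end{document}
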